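\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}

\begin{document}

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus $g\ge 3$ and $N$ the number
of its distinct Weierstrass points. Hurwitz showed that $N\ge 2g+2$, with equality
exactly for hyperelliptic curves. For the remaining curves, the known general lower
bounds come from estimates for the weight of a single point and have the form
$2g+O(1)$.

Here we show that every non-hyperelliptic curve satisfies $N\ge 4g$, and that
$N>6g-8\sqrt g$ once $g\ge 36$. If the general osculating hyperplane of the canonical
curve has no second point of tangency, then $N\ge 6g-6$. The last bound is attained
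for $g=3$ and $g=5$.
\end{abstract}

\title[The number of Weierstrass points]{The number of Weierstrass points on a
non-hyperelliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g\ge 3$, with
canonical class $K$ and jacobian $J$. Throughout the paper we put
$$n:=g-1.$$
At a point $P\in C$, the nonzero holomorphic differentials have $g$ distinct orders
of vanishing
$$0=a_0<a_1<\dots<a_n\le 2n.$$
The point $P$ is a {\sl Weierstrass point} if $a_n>n$, and it is {\sl subcanonical}
if $a_n=2n$. Its {\sl weight} is $\sum_i(a_i-i)$. We denote by $\omega_P$ the
differential, unique up to a scalar, that vanishes to order $a_n$ at $P$. It cuts
out the osculating hyperplane of the canonical curve at $P$. Let $W$ be the set of
Weierstrass points and $N:=\#(W)$.

The problem of finding how small $N$ can be goes back to Hurwitz. The main known
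facts are these.

\begin{itemize}
\item[(i)] The weights add up to $g^3-g$. One has $N\ge 2g+2$, with equality if and
only if $C$ is hyperelliptic \cite{Hurwitz}.
\item[(ii)] If $C$ is not hyperelliptic, then $N\ge 2g+6$ (see, e.g.,
\cite[Ch.~VII]{Miranda}).
\item[(iii)] T. Kato \cite{Kato} found the largest weight that can occur on a
non-hyperelliptic curve. It is $g(g-1)/3$ for $g=3,4,6,7,9$, and $(g^2-5g+10)/2$ for
all other $g$. Dividing $g^3-g$ by this number gives a lower bound for $N$ of the
form $2g+10+O(1/g)$.
\end{itemize}

Curves all of whose Weierstrass points have the largest possible weight were studied
in \cite{DelCentina,KeemMartens}. Since Kato's estimate is sharp, a bound for the
weight of one point cannot raise the coefficient $2$ of $g$. We know of no earlier
result that raises it for all non-hyperelliptic curves. Our two theorems raise it
to~$6$.

\begin{thm}\label{all}
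Let $C$ be a non-hyperelliptic curve of genus $g\ge 3$.
\begin{enumerate}
\item[(1)] We have $N\ge\min(6g-6,\ 4g+4)$. In particular, $N\ge 4g$.
\item[(2)] If $g\ge 36$, then $N\ge 6g-8\sqrt g+2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{sharp}
Let $C$ be a non-hyperelliptic curve of genus $g\ge 3$ with at least one of the
following properties.
\begin{itemize}
\item[(a)] For some $P\in C$, the divisor $\operatorname{div}(\omega_P)-nP$ consists
of $n$ distinct points.
\item[(b)] $\operatorname{End}(J)=\mathbb Z$.
\item[(c)] $C$ has at least $2g$ subcanonical points.
\end{itemize}
Then $N\ge 6g-6$. If equality holds, then every Weierstrass point of $C$ is
subcanonical.
\end{thm}

\begin{Rem}
Two classical curves attain the bounds of Theorem~\ref{all}(1) and
Theorem~\ref{sharp}. The Fermat quartic has $g=3$ and $N=12$. The curve
$$u^2=2xy,\qquad v^2=x^2-y^2,\qquad w^2=x^2+y^2$$
in $\PP^4$ has $g=5$ and $N=24$ (cf.\ \cite{DelCentina}). Indeed, at the point
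$x=v=w=1$, $y=u=0$ the forms $x,\ u,\ y,\ w-v,\ v+w-2x$ vanish to orders
$0,1,2,4,8$, so this point has weight $5$. Sign changes and the octahedral symmetries
of the $(x:y)$-line carry it to each of the $24$ points with $uvw=0$. These points
exhaust the total weight $120$.
\end{Rem}

\begin{Rem}
We have not been able to prove that (a) holds for every non-hyperelliptic curve.
This is the reason for the term $8\sqrt g$ in Theorem~\ref{all}. Property (a) is a
case of the problem of osculating degeneration \cite{Kaji,GM,BP}. It would follow
from the general assertion on smooth curves announced in \cite{GM}, but that
assertion cannot be used as it stands. The polynomial $(y-1)^7(y+1)^2$ has no terms
in $y^3$ and $y^6$. Therefore, for every $c\ne0$, the osculating hyperplane at $y=c$
of the smooth curve $(1:y:y^2:y^4:y^5:y^7:y^8:y^9)$ is tangent to it at $y=-c$.
\end{Rem}

Our proofs treat all Weierstrass points at once, as points of high multiplicity on a
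single divisor $T\subset C\times C$. Section~\ref{sec2} collects two inequalities for
divisors on $C\times C$. In Section~\ref{sec3} we construct $T$ and describe it near
the diagonal. Theorems~\ref{all} and~\ref{sharp} are deduced in Section~\ref{sec4}.

\section{Preliminaries}\label{sec2}

From now on $C$ is not hyperelliptic. We freely use the Riemann--Roch theorem and two
other standard facts \cite[Ch.~I and III]{ACGH}.

\begin{itemize}
\item At all but finitely many points, the orders of vanishing of a linear system of
dimension $r$ are $0,1,\dots,r$.
\item (Clifford's theorem.) If $Z$ is an effective divisor with $0<\deg Z\le 2n$, then
$\dim|Z|\le\frac12\deg Z$, and equality forces $Z\sim K$.
\end{itemize}

Let $p_1,p_2:C\times C\to C$ be the projections and $\Delta$ the diagonal. Let $F_i$
be the numerical class of a fibre of $p_i$. Then $\Delta^2=-2n$, and the canonical
class of $C\times C$ is numerically equivalent to $2n(F_1+F_2)$. For a divisor $D$
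with rational coefficients we put
$$e(D):=D\cdot F_1,\qquad f(D):=D\cdot F_2,$$
$$\gamma(D):=\frac{D\cdot\Delta-e(D)-f(D)}{2g},\qquad
\theta(D):=e(D)f(D)-\frac{D^2}{2}.$$
When the divisor is clear, we write just $e,f,\gamma,\theta$. The function $\gamma$ is
linear, and
\begin{equation}\label{gamma}
\gamma(F_1)=\gamma(F_2)=0,\qquad \gamma(\Delta)=-1.
\end{equation}

By a {\sl correspondence} we mean a nonzero effective divisor $\Gamma$ on $C\times C$
that contains no fibre of $p_1$ or $p_2$. For $P\in C$, let $\Gamma(P)$ be the divisor
of degree $e(\Gamma)$ that $\Gamma$ cuts out on $\{P\}\times C$. Let
$\mu_P=\mu_P(\Gamma)$ be the multiplicity of $\Gamma$ at the point $(P,P)$.

\begin{prop}\label{basic}
Every reduced correspondence $\Gamma$ satisfies
$$g\gamma^2\ \le\ \theta\ \le\ ef+ne-\frac12\sum_{P\in C}\mu_P(\mu_P-1).$$
\end{prop}

\begin{proof}
The Castelnuovo--Severi inequality \cite[Ch.~V, Ex.~1.9]{Hartshorne} says that
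$\theta(D)\ge0$ for every $D$. For rational $\lambda$ we have
$$\theta(\Gamma+\lambda\Delta)=\theta-2g\gamma\lambda+g\lambda^2.$$
The choice $\lambda=\gamma$ gives the first inequality.

Let $g_i$ be the geometric genera of the components of $\Gamma$. Each component is
mapped onto $C$ by $p_2$. By the Riemann--Hurwitz formula,
$\sum_i(2g_i-2)\ge 2nf$. A point of multiplicity $\mu$ on a reduced curve in a smooth
surface has $\delta$-invariant at least $\mu(\mu-1)/2$. The adjunction formula now
gives
$$\Gamma^2+2n(e+f)=\sum_i(2g_i-2)+2\sum_{z\in\Gamma}\delta_z
\ \ge\ 2nf+\sum_P\mu_P(\mu_P-1).$$
This is the second inequality.
\end{proof}

\section{The osculating correspondence}\label{sec3}

The correspondence below sends $P$ to the residual zeros of $\omega_P$. Related
Wronskian divisors on the square of a general curve are studied in \cite{CEG}. The
passage to leading monomials at a point of the diagonal follows an idea of Kaji
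\cite{Kaji}; see also \cite{BP}.

\begin{prop}\label{T}
There is a correspondence $T$ with the following properties.
\begin{itemize}
\item[(i)] $nP+T(P)=\operatorname{div}(\omega_P)$ for every $P\in C$.
\item[(ii)] $e(T)=\gamma(T)=n$.
\item[(iii)] Let $\Gamma\le T$ be a correspondence. Then $\mu_P(\Gamma)$ is the
coefficient of $P$ in $\Gamma(P)$, it vanishes for $P\notin W$, and
$$\Gamma\cdot\Delta=\sum_{P\in W}\mu_P(\Gamma).$$
\item[(iv)] Let $\Gamma$ be a correspondence and $k\ge1$ an integer with
$k\Gamma\le T$. Then for all $P\notin W$,
$$h^0\bigl(K-(g-k)P-\Gamma(P)\bigr)=k.$$
\end{itemize}
\end{prop}

\begin{proof}
Choose a basis $\omega_0,\dots,\omega_n$ of $H^0(K)$. In a local coordinate $x$ on the
first factor, write $\omega_i=\phi_i(x)\,dx$. Let $G$ be the determinant whose first
$n$ rows are
$$\bigl(\phi_0^{(j)}(x),\dots,\phi_n^{(j)}(x)\bigr),\qquad 0\le j<n,$$
and whose last row is $(p_2^*\omega_0,\dots,p_2^*\omega_n)$. It is a nonzero global
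section of $p_1^*K^{\otimes n(n+1)/2}\otimes p_2^*K$, and its divisor does not depend
on the basis. By Taylor's formula, this divisor contains $n\Delta$. We define $T$ by
removing from it $n\Delta$ and all fibres of $p_1$. Then $T$ is numerically equivalent
to $mF_1+2nF_2-n\Delta$ for some integer $m$. Together with \eqref{gamma}, this
gives (ii).

Now fix $P$. Take the coordinate $x$ centred at $P$, and take a basis with
$\phi_i=x^{a_i}+\cdots$. The Wronskian of the $n$ functions $\phi_j$, $j\ne i$, vanishes
at $P$ to order exactly $\sum_{j\ne i}a_j-\binom n2$, because its leading coefficient
is a Vandermonde determinant. Expand $G$ along the last row and divide by the largest
possible power of $x$. We find that, over a neighbourhood of $P$, the divisor
$T+n\Delta$ has the equation
\begin{equation}\label{H}
H=\sum_{i=0}^n w_i(x)\,p_2^*\omega_i,\qquad
w_i(x)=c_ix^{a_n-a_i}\bigl(1+O(x)\bigr),\quad c_i\ne0.
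\end{equation}
Setting $x=0$, we get (i).

Suppose that $T$ contains a fibre $C\times\{Q\}$. Then every $\omega_P$ lies in the
$n$-dimensional space $H^0(K-Q)$. But at a general point the nonzero elements of this
space vanish to order less than $n$. So $T$ is a correspondence.

Let $y$ be the same coordinate on the second factor. The homogeneous part of lowest
degree of $H$ at $(P,P)$ is
$$\sum_{i=0}^n c_i\,x^{a_n-a_i}y^{a_i}=(y-x)^n\,\Phi(x,y).$$
Here $\Phi$ has degree $a_n-n$ and defines the tangent cone of $T$. It is not
divisible by $x$, since $c_n\ne0$. It is not divisible by $y-x$ either. Otherwise we
would have $\sum_ic_ia_i^j=0$ for $0\le j\le n$, which forces all $c_i$ to vanish.

Thus the tangent cone of any $\Gamma\le T$ at $(P,P)$ contains neither the direction
of $\{P\}\times C$ nor that of $\Delta$. The local intersection numbers of $\Gamma$
with these two curves are therefore both equal to $\mu_P(\Gamma)$. Since
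$\mu_P(\Gamma)\le a_n-n$, we obtain (iii).

Finally, let $P\notin W$, so that $a_i=i$. Note that $k\le n$ by (ii). By \eqref{H},
the differential $\partial_x^jH|_{x=0}$ is a linear combination of
$\omega_{n-j},\dots,\omega_n$ in which $\omega_{n-j}$ does occur. Hence these
differentials, for $0\le j<k$, form a basis of $H^0(K-(g-k)P)$.

Near each point of $\{P\}\times C$, the section $H$ is divisible by the $k$th power
of a local equation of $\Gamma$. So each of these $k$ differentials vanishes on the
divisor $\Gamma(P)$. By (iii), $P$ does not occur in $\Gamma(P)$, and (iv) follows.
\end{proof}

\section{Proof of Theorems \ref{all} and \ref{sharp}}\label{sec4}

The argument has three steps. The first gives a lower bound for $N$ in terms of any
reduced part of $T$; this is enough when $T$ itself is reduced. The second improves
the bound for proper parts of $T$ and yields Theorems~\ref{sharp} and~\ref{all}(1).
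The third shows that components of large multiplicity have small $\gamma$, which
yields Theorem~\ref{all}(2).

\subsection*{Step 1}
All our estimates rest on the next inequality.

\begin{prop}\label{main}
Let $\Gamma\le T$ be a reduced correspondence, and put
$\nu_P:=e(\Gamma)-\mu_P(\Gamma)\ge0$. Then
\begin{equation}\label{key}
(N+2n)\,e(e+1)\ \ge\ 2g(e+\gamma)^2+\sum_{P\in W}\nu_P(\nu_P+1).
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{T}(iii) and the definition of $\gamma$,
$$f=\sum_{P\in W}\mu_P-e-2g\gamma.$$
Substituting this into Proposition~\ref{basic}, we obtain
$$2g\gamma^2+4ge\gamma+2e^2-2ne\ \le\ \sum_{P\in W}\mu_P(2e+1-\mu_P).$$
The left-hand side equals $2g(e+\gamma)^2-2ne(e+1)$. The summand on the right equals
$e(e+1)-\nu_P(\nu_P+1)$.
\end{proof}

\begin{cor}\label{reduced}
If $T$ is reduced, then $N\ge 6g-6$. In case of equality, all Weierstrass points are
subcanonical.
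\end{cor}

\begin{proof}
Take $\Gamma=T$, so that $e=\gamma=n$. Then \eqref{key} reads
$$gn\,(N-6n)\ \ge\ \sum_{P\in W}\nu_P(\nu_P+1).$$
By Proposition~\ref{T}(i) and (iii), $\nu_P=0$ if and only if $P$ is subcanonical.
\end{proof}

\subsection*{Step 2}
A correspondence $\Gamma$ defines an endomorphism $u_\Gamma$ of $J$ by
$$u_\Gamma([P-P'])=[\Gamma(P)-\Gamma(P')].$$
Let $U_\Gamma$ be its differential at the origin, a linear operator on $H^0(K)^*$. For
$P\in C$, let $\ell_P\subset H^0(K)^*$ be the line spanned by evaluation at $P$. It is
the image of the differential of the Abel--Jacobi map at $P$.

\begin{lem}\label{proper}
Let $\Gamma\le T$ be a correspondence with $\Gamma\ne T$.
\begin{itemize}
\item[(i)] The operator $U_\Gamma$ is not a scalar.
\item[(ii)] There are at most $2g-1$ points $P$ with $\Gamma(P)=e(\Gamma)P$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $P$ vary in a small general disc in $C\setminus W$. We may write
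$$T(P)=\sum_jk_jQ_j,\qquad \Gamma(P)=\sum_jl_jQ_j,\qquad 0\le l_j\le k_j,\quad k_j>0.$$
Here the $Q_j$ are distinct points that depend holomorphically on $P$. Their
derivatives are nonzero, because $T$ contains no fibre of $p_2$. Differentiating the
Abel--Jacobi images of $P$ and $Q_j$, we get nonzero vectors $\xi\in\ell_P$ and
$\xi_j\in\ell_{Q_j}$. Since $nP+T(P)\sim K$, they satisfy
$$\sum_jk_j\xi_j=-n\xi,\qquad \sum_jl_j\xi_j=U_\Gamma\xi.$$
We have $h^0(T(P))=h^0(K-nP)=1$, hence $h^0(\sum_jQ_j)=1$. By Riemann--Roch, the
vectors $\xi_j$ are linearly independent.

Suppose that $U_\Gamma$ is a scalar $\lambda$. Then $l_j=-\lambda k_j/n$ for all $j$.
Summing over $j$ gives $\lambda=-e$, so $u_\Gamma$ is multiplication by $-e$. All the
divisors $eP+\Gamma(P)$ therefore belong to one linear system of degree $2e$. At every
point, this system has a member of multiplicity at least $e$, so its dimension is at
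least $e$. As $0<e<n$, this contradicts Clifford's theorem.

(ii) Suppose that $\Gamma(P)=eP$. By Proposition~\ref{T}(iii), $\Gamma$ has multiplicity
$e$ at $(P,P)$. In coordinates centred at $P$, it thus has an equation
$$y^e+b_1(x)y^{e-1}+\dots+b_e(x)=0,\qquad b_i(x)=O(x^i).$$
Its roots $y_1,\dots,y_e$ are $O(|x|)$. For a holomorphic differential $\phi(y)\,dy$
we get
$$\sum_{j=1}^e\int_0^{y_j}\phi(y)\,dy=-b_1'(0)\,\phi(0)\,x+O(|x|^2).$$
This means that $U_\Gamma$ acts on $\ell_P$ as the scalar $-b_1'(0)$. So $\ell_P$ lies
in an eigenspace of $U_\Gamma$.

By (i), each eigenspace has dimension $s\le n$. Suppose that it contains $\ell_P$ for
$d>0$ distinct points $P$, and let $Z$ be the sum of these points. Then $Z$ is
special and $\dim|Z|\ge d-s$. By Clifford's theorem, $d\le 2s$, and equality forces
$s=n$. The dimensions of the eigenspaces add up to at most $g$. So there are at most
$2g$ points in all. If there were exactly $2g$, then $g$ would be a multiple of
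$n=g-1\ge2$, which is false.
\end{proof}

We can now prove Theorem~\ref{sharp}. In case (a), some divisor $T(P)$ is reduced, and
hence so is $T$. In case (b), every $U_\Gamma$ is a scalar. In case (c), at least $2g$
points satisfy $T(P)=nP$, and thus $\Gamma(P)=e(\Gamma)P$ for every $\Gamma\le T$. In
both of these cases, Lemma~\ref{proper} shows that $T$ is the only correspondence
contained in $T$, so $T$ is reduced. Theorem~\ref{sharp} follows from
Corollary~\ref{reduced}.

Components with $e=1$ need a separate estimate. We obtain it by the classical device
for counting the fixed points of an automorphism.

\begin{lem}\label{graph}
Let $\Gamma$ be a correspondence with $e(\Gamma)=1$ and $k\Gamma\le T$, where $k\ge1$.
Then $\gamma(\Gamma)\le 1-k/g$.
\end{lem}

\begin{proof}
The curve $\Gamma$ is the graph of a nonconstant map $\sigma:C\to C$. Since $g\ge2$,
this map is an automorphism. Let $t$ be the number of its fixed points. By
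Proposition~\ref{T}(iii), they all lie in $W$, and $\gamma=(t-2)/(2g)$.

Choose $P\notin W$. By Proposition~\ref{T}(iv) and Riemann--Roch,
$$h^0\bigl((g-k)P+\sigma P\bigr)=2.$$
As $h^0((g-k)P)=1$, there is a function $\varphi$ with polar divisor $bP+\sigma P$,
where $0\le b\le g-k$. If $\varphi\circ\sigma=\varphi$, then $b=1$ and $C$ is
hyperelliptic. So $\varphi-\varphi\circ\sigma$ is a nonzero function of degree at most
$2(g-k+1)$. It vanishes at every fixed point of $\sigma$, because no fixed point is a
pole of $\varphi$. Hence $t\le 2(g-k+1)$.
\end{proof}

We turn to Theorem~\ref{all}(1). By Corollary~\ref{reduced}, it suffices to show that
$N\ge 4g+4$ when $T$ is not reduced. Both $e$ and $\gamma$ are linear, and
$\gamma(T)=e(T)$. So $T$ has an irreducible component $\Gamma$, taken with
multiplicity one, such that $\gamma\ge e$. By Lemma~\ref{graph}, $e\ge2$.

Since $\Gamma\ne T$, Lemma~\ref{proper}(ii) shows that $\nu_P\ge1$ for all but at most
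$2g-1$ points of $W$. Now \eqref{key} gives
$$(N+2n)\,e(e+1)\ \ge\ 8ge^2+2(N-2g+1),$$
that is,
$$N\ \ge\ \frac{6e+4}{e+2}\,g+\frac{2(e^2+e+1)}{e^2+e-2}.$$
If $e=2$, the right-hand side is $4g+7/2$. If $e\ge3$, then $g\ge5$ because $e<n$, and
the right-hand side exceeds $22g/5+2\ge 4g+4$. Since $N$ is an integer, $N\ge4g+4$ in
both cases. This proves Theorem~\ref{all}(1).

\subsection*{Step 3}
A multiple component of $T$ gives rise to special line bundles on $C$, by
Proposition~\ref{T}(iv). We exploit them by means of the secant bundle construction
(cf.\ \cite[Ch.~VIII]{ACGH}).

\begin{lem}\label{secant}
Let $\Gamma$ be a reduced correspondence with $k\Gamma\le T$, where $k\ge1$.
\begin{itemize}
\item[(i)] We have $\theta\ge kf$.
\item[(ii)] If $k>e$, then
$\displaystyle\Bigl(\frac{\gamma}{e}\Bigr)^2<\frac1e+\frac1{k-e}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose points $P\notin W$ and $P'\ne P$, and put
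$$Z:=\Gamma(P),\qquad L:=\OO_C\bigl((g-k)P+Z-P'\bigr).$$
Then $\deg L=n-k+e$. By Proposition~\ref{T}(iv), $h^1(L)\ge k$, and therefore
$h^0(L)\ge e$. On the other hand,
$$h^0(L(-Z))=h^0\bigl((g-k)P-P'\bigr)=0.$$
As $\deg Z=e$, the restriction map $H^0(L)\to H^0(L|_Z)$ is an isomorphism.

The map $p_1:\Gamma\to C$ is finite and flat of degree $e$. Hence
$$\mathcal E:=p_{1*}\bigl(p_2^*L|_\Gamma\bigr)$$
is a vector bundle of rank $e$ on $C$, and its fibre at $P$ is $H^0(L|_Z)$. The natural
map $H^0(L)\otimes\OO_C\to\mathcal E$ is an isomorphism at $P$. Its determinant is thus
a nonzero section of $\det\mathcal E$, so $\deg\mathcal E\ge0$. Riemann--Roch on $C$
and on $\Gamma$, together with the adjunction formula, gives
\begin{align*}
\deg\mathcal E&=\chi(\mathcal E)+ne=f\deg L+\chi(\OO_\Gamma)+ne\\
&=f(n-k+e)-\tfrac12\Gamma^2-n(e+f)+ne=\theta-kf.
\end{align*}

(ii) By (i) and Proposition~\ref{basic}, $kf\le\theta\le ef+ne$. So $f\le ne/(k-e)$.
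Using Proposition~\ref{basic} again, we get
$$g\gamma^2\le ef+ne\le\frac{nek}{k-e}=ne^2\Bigl(\frac1e+\frac1{k-e}\Bigr).$$
It remains to note that $n<g$.
\end{proof}

We finish with Theorem~\ref{all}(2). Let $g\ge36$ and $\rho:=1-1/\sqrt g$. The claim is
equivalent to $N+2n\ge 8g\rho$. Assume, to the contrary, that $N+2n<8g\rho$. Then
\eqref{key} shows that every reduced correspondence $\Gamma\le T$ satisfies
$$e+\gamma<2\sqrt{e\cdot\rho(e+1)}\le e+\rho(e+1).$$
In other words,
\begin{equation}\label{layer}
\gamma(\Gamma)<\rho\,\bigl(e(\Gamma)+1\bigr).
\end{equation}

Write $T=T'+T''$. Here $T'$ consists of the components whose multiplicity is at most
$\sqrt g+1$, and $T''$ consists of the others, all taken with their multiplicities in
$T$. The divisor $T'$ is a sum of at most $\sqrt g+1$ reduced correspondences: the
$j$th summand is the union of its components of multiplicity at least $j$. Adding the
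inequalities \eqref{layer} for these summands, we get
\begin{equation}\label{low}
\gamma(T')<\rho\,\bigl(e(T')+\sqrt g+1\bigr).
\end{equation}
This also holds if $T'=0$.

Now let $\Gamma$ be an irreducible component of $T''$. Its multiplicity $k$ exceeds
$\sqrt g+1$, so $k\ge8$. We claim that $\gamma\le\rho e$. If $e=1$, this follows from
Lemma~\ref{graph}. Let $e\ge2$. From $ke\le n$ we get $e<\sqrt g-1$, hence $k-e\ge3$.
Moreover, $k-e\ge6$ if $e=2$. In either case Lemma~\ref{secant}(ii) gives
$$\Bigl(\frac\gamma e\Bigr)^2<\frac1e+\frac1{k-e}\le\frac23<\frac{25}{36}\le\rho^2,$$
as claimed. By linearity, $\gamma(T'')\le\rho\,e(T'')$. Adding this to \eqref{low} and
using Proposition~\ref{T}(ii), we arrive at
$$n=\gamma(T)<\rho\,\bigl(n+\sqrt g+1\bigr)
=\Bigl(1-\frac1{\sqrt g}\Bigr)\bigl(g+\sqrt g\bigr)=n.$$
This contradiction proves Theorem~\ref{all}(2).

\begin{Rem}
Our results do not determine the least value of $N$ for non-hyperelliptic curves of a
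given genus $g\ne3,5$. We do not know whether it grows linearly with $g$. It grows at
most quadratically. Indeed, each of the $2n$ ramification points of a double cover of
an elliptic curve has weight at least $(g-2)(g-3)/2$, so such a cover has
$N\le 6n^2+2n$.
\end{Rem}

\end{document}
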